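\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}

\title{Equal--Weight Quadrature of Linear Size on Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Positive quadrature formulas exact on a space $\Pi$ of continuous functions exist with about $\dim\Pi$ nodes. Kane conjectured that for invariant spaces on connected homogeneous spaces, $\mathcal O(\dim\Pi)$ nodes suffice even if all weights must be equal, and he noted that this is open already for the circle. We prove the conjecture for every space invariant under left and right translations on a compact connected Lie group. The constant depends only on the semisimple part of the group, and is absolute for tori and the classical groups. In particular, for any $M$ nonzero integers $n_j$ there are $\mathcal O(M)$ complex numbers $z_k$ of modulus one with $\sum_k z_k^{n_j}=0$ for all $j$. Also, exact unitary $t$-designs exist with size linear in the number of conditions, uniformly in $t$ and the dimension.
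\end{abstract}

\section{Introduction}

By Tchakaloff's theorem, a probability measure on a compact space can be replaced by a convex combination of $M+1$ point masses without changing the integrals of $M$ given continuous real functions. The resulting formula integrates any continuous $f$ with an error at most twice the uniform distance from $f$ to the span of these functions and the constants. Mhaskar \cite{Mh} begins his study of quadrature measures with this theorem. The first question he lists is whether the nodes can be placed so that the weights are equal.

Exact formulas with equal weights are called \emph{designs}. On a path connected space with a measure of full support they always exist \cite{SZ}, and the problem is their size. Bondarenko, Radchenko and Viazovska \cite{BRV} proved that $\mathcal O(M)$ nodes suffice for the polynomials up to a given degree on a fixed sphere. This was extended to algebraic manifolds in \cite{EMO}, and to diffusion polynomials on compact Riemannian manifolds in \cite{GG}. These results concern spaces that contain \emph{all} frequencies up to a bound, and the number of nodes is governed by that bound.

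For an arbitrary invariant space of $M$ mean zero functions on a path connected homogeneous space, Kane \cite{Kane} obtained designs of every size above $M(M-1)$. He conjectured that $\mathcal O(M)$ is the truth, and singled out the circle: given $M$ nonzero integers $n_j$, are there $\mathcal O(M)$ numbers $z_k$ with $|z_k|=1$ and $\sum_kz_k^{n_j}=0$ for all $j$?

In this paper we answer that question affirmatively, and prove the conjecture for all spaces invariant under two-sided translations on compact connected Lie groups. We do not settle the conjecture in its full generality. Spaces on a nonabelian group that are invariant on one side only are not covered. Moreover, when the group has several simple factors, our constant depends on those factors.

The main work concerns the circle. Each node starts as a uniform distribution and is localized one binary digit at a time. The error made in choosing digits for half of the nodes is cancelled exactly by small changes in the distributions of the other half. This is possible as long as the Christoffel function (the diagonal of the reproducing kernel) of the current measure is small at every node. The frequencies may occupy arbitrarily many scales, so we cannot afford to lose a fixed factor at each digit. We show that the losses are summable by following the kernel of each set of consecutive frequencies outwards from its median.

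The digits are chosen by a rounding theorem. It rests on the solution of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL}, and its proof adapts the determinantal barrier and matrix Poincar\'e method of Akbas and Sra \cite{AS1,AS2}. To pass from the circle to nonabelian groups we also use a sampling theorem of Dai and Kosov \cite{DK}. These four works are recent preprints, and we state exactly what we take from them.

Section~\ref{setup} fixes the notation, and Section~\ref{main} states the results. Section~\ref{prep} contains the estimates that are assembled into proofs in Section~\ref{proofs}.

\section{The Set-up}\label{setup}

\subsection{Invariant Spaces on Groups}

Let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$ and Haar probability measure $\mu^*$. A finite dimensional space $\Pi\subset C(G)$ is \emph{invariant} if it is closed under left and right translations. It is then spanned by the matrix entries of finitely many irreducible representations $\pi$, of degrees $d_\pi$, and $\dim\Pi=\sum d_\pi^2$.

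\begin{definition}
A \textbf{design of size $N$} for $\Pi$ is a list of points $x_1,\dots,x_N\in G$, not necessarily distinct, such that
$$
\frac1N\sum_{k=1}^N\phi(x_k)=\int_G\phi\,d\mu^*,\qquad \phi\in\Pi .
$$
\end{definition}

If a space of dimension $u$ is closed under right translations, the sum of the squared moduli of an orthonormal basis is the constant $u$. Its elements therefore satisfy
\begin{equation}\label{nik}
\|\phi\|_\infty^2\le u\|\phi\|_2^2,\qquad \|\phi\|_\infty\le u\|\phi\|_1 .
\end{equation}

\subsection{Systems of Trigonometric Polynomials}

Restricting $\Pi$ to $N$ cosets of a circle subgroup leads to the following notion.

\begin{definition}
A \textbf{system on $N$ circles} consists of a finite nonempty set $\Lambda=-\Lambda\subset\Z\setminus\{0\}$, numbers $m_n>0$, and complex linear spaces $V_n=\overline{V_{-n}}$, $n\in\Lambda$. The elements of $V_n$ are functions $x\mapsto e^{2\pi inx}v$ with $v\in\mathbb C^N$, and they satisfy
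\begin{equation}\label{atom}
|v_k|^2\le m_n\sum_{l=1}^N|v_l|^2,\qquad k=1,\dots,N .
\end{equation}
\end{definition}

For $I\subseteq\R$ we put $V_I=\bigoplus_{n\in I\cap\Lambda}V_n$ and call $m(I)=\sum_{n\in I\cap\Lambda}m_n$ the \emph{mass} of $I$. We write $V=V_\R$. The components of $\phi\in V$ are $\phi_1,\dots,\phi_N$. Translation is denoted by $\tau_u\phi=\phi(\cdot+u)$ and differentiation by $\partial$. The operator $b(D)$ multiplies $e^{2\pi inx}$ by $b(n)$.

\medskip\noindent\textbf{Constant convention:}
\textit{The symbols $c,c_0,C,\dots$ denote positive absolute constants unless stated otherwise. We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. The constant $\epsilon_0$ of Theorem~\ref{circles} is chosen after all other constants in its proof.}

\section{Main Results}\label{main}

\begin{theorem}\label{groups}
Let $G$ be a compact connected Lie group. There is a constant $C_G$, depending only on $[\mathfrak g,\mathfrak g]$, such that every nonzero invariant space $\Pi$ has a design of size $N$ for every integer $N\ge C_G\dim\Pi$. If $[\mathfrak g,\mathfrak g]$ is zero or simple, then $C_G$ can be taken to be an absolute constant.
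\end{theorem}

Thus the error estimate that comes with Tchakaloff's theorem holds with equal weights, at the price of a constant factor in the number of nodes:
$$
\Big|\int_Gf\,d\mu^*-\frac1N\sum_kf(x_k)\Big|\le2\min_{\phi\in\Pi+\mathbb C}\|f-\phi\|_\infty,\qquad f\in C(G).
$$
Taking $G$ to be a torus gives the following. The case $d=1$ is Kane's question.

\begin{corollary}
Let $d\ge1$, let $n_1,\dots,n_M\in\Z^d\setminus\{0\}$, and let $N\ge CM$. There are $x_1,\dots,x_N\in\R^d/\Z^d$ with $\sum_ke^{2\pi i\,n_j\cdot x_k}=0$ for $j=1,\dots,M$.
\end{corollary}

The order is best possible: for the exponents $1,\dots,M$, Newton's identities force $N>M$.

A \emph{unitary $t$-design} is a design on $\mathrm U(d)$ for the span of the entries of $g^{\otimes t}\otimes\bar g^{\otimes t}$. Let $D(d,t)\le\binom{d^2+t-1}{t}^2$ be the dimension of this span. Weighted designs of size at most $D(d,t)$ exist \cite{RS}. With equal weights, the bound in \cite{Kane} is quadratic in $D(d,t)$, and the constant in \cite{GG} depends on $d$. Theorem~\ref{groups} gives a uniform linear bound.

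\begin{corollary}
For all $d,t\ge1$ and every $N\ge C\,D(d,t)$, there is a unitary $t$-design of size $N$ in $\mathrm U(d)$.
\end{corollary}

The heart of Theorem~\ref{groups} is the next statement.

\begin{theorem}\label{circles}
There is $\epsilon_0>0$ such that for every system on $N$ circles with $m(\Lambda)\le\epsilon_0$, there are $x_1,\dots,x_N\in\R$ with
$$
\sum_{k=1}^N\phi_k(x_k)=0,\qquad\phi\in V .
$$
\end{theorem}

Moving nodes along a maximal torus has no effect on the functions fixed by that torus. These form a small part of $\Pi$, so we can treat them by a cruder argument that loses a logarithm. We regard $X\in\mathfrak g$ as the derivative $X\phi(g)=\frac d{ds}\phi(ge^{sX})|_{s=0}$.

\begin{proposition}\label{crude}
Let $\mathfrak g$ carry an $\mathrm{Ad}$-invariant Euclidean norm whose closed unit ball is mapped onto $G$ by $\exp$. Let $U$ be a space of dimension $u\ge1$ of real continuous mean zero functions, closed under right translations. Let $F\ge2$ and $N_0\ge0$, and let $\ell$ be a real linear functional on $U$. Suppose that
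$$
\|X\phi\|_1\le F|X|\,\|\phi\|_1,\qquad|\ell(\phi)|\le N_0\|\phi\|_1,\qquad\phi\in U,\ X\in\mathfrak g .
$$
Then for every integer $N_1\ge C(N_0+u\log(F\dim G))$ there are $y_1,\dots,y_{N_1}\in G$ with $\sum_i\phi(y_i)=\ell(\phi)$ for all $\phi\in U$.
\end{proposition}

\section{Preparatory Results}\label{prep}

\subsection{Results on Rounding and Sampling}

We quote four known results.

\begin{proposition}\label{known}\
\begin{enumerate}
\item[\rm(a)] {\rm\cite[Theorem 1.1]{GFL}} Finitely many vectors of Euclidean norm at most $1$ have a signed sum of $\ell^\infty$ norm at most $3\sqrt{2\pi}$.

\item[\rm(b)] {\rm(\cite[Corollary 2.3]{GFL}, in the form given in \cite[Section 3.1]{AS2})} Let $\Omega=-\Omega\subseteq\R^n$ be open and convex. Suppose a probability density in $W^{1,1}(\R^n)$ vanishes outside $\Omega$ and has a finite Fisher information matrix $\mathcal I$. If $a_k^T\mathcal Ia_k<1/9$ for all $k$, then some signed sum $\sum\pm a_k$ lies in $\Omega$.

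\item[\rm(c)] {\rm(\cite[Theorem 4]{CE}; for convex domains, \cite[Lemma 2.3]{AS1})} Let $\mathcal W$ be a smooth, integrable, positive definite matrix weight on an open convex set, and let $\Gamma_k=\mathcal W^{-1}\partial_k\mathcal W$. Suppose that at every point, for all vectors $u_k$,
\begin{equation}\label{curv}
-\sum_{k,l}\langle\mathcal W(\partial_l\Gamma_k)u_k,u_l\rangle\ge\tfrac12\sum_k\langle\mathcal Wu_k,u_k\rangle .
\end{equation}
Then $\inf_a\int\langle\mathcal W(\Phi-a),\Phi-a\rangle\le2\int\sum_k\langle\mathcal W\partial_k\Phi,\partial_k\Phi\rangle$ for every smooth, bounded vector function $\Phi$ with bounded gradient. The infimum is over constant vectors.

\item[\rm(d)] {\rm\cite[Theorem 1.1]{DK}} Suppose that $\sup|\phi|^2\le H\|\phi\|_2^2$ on a nonzero finite dimensional space of functions on a probability space. Then there are $m\lesssim H$ points $z_i$ such that, on this space,
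$$
\tfrac12\|\phi\|_p^p\le\frac1m\sum_i|\phi(z_i)|^p\le\tfrac32\|\phi\|_p^p,\qquad p=1,2 .
$$
\end{enumerate}
\end{proposition}

We also use an observation from \cite{LSV}. Suppose every subfamily of $(a_k)$ has a signed sum in a closed symmetric convex set. Then for any $p_k\in[0,1]$ there are $\omega_k\in\{0,1\}$ with $\sum(\omega_k-p_k)a_k$ in that set. (For dyadic $p_k$, remove the binary digits one at a time, starting from the last.)

Let $Z$ be a linear map from a real Hilbert space with orthonormal basis $(e_k)$ into the Hermitian matrices. We put
$$
v(Z)=\max\Big\{\Big\|\sum_kZ(e_k)^2\Big\|,\ \sup_{|y|\le1}\|Z(y)\|_\HS^2\Big\}.
$$
If instead $Z$ takes values in a Hilbert space, we put $v(Z)=\sum_k\|Z(e_k)\|^2$, and $\|\cdot\|_\HS$ means the norm of that space. In both cases $v(Z\circ T)\le\|T\|^2v(Z)$.

The next theorem is a variant of the variance--Frobenius criterion of \cite{AS2}. Its new feature is the factor $v(Z_\alpha)^2$, which makes constraints of small variance cheap.

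\begin{theorem}\label{round}
There is $c_0>0$ with the following property. Let $Z_\alpha$ be finitely many maps on $\R^n$, of either kind, such that
$$
\max_\alpha v(Z_\alpha)\le c_0,\qquad\max_k\sum_\alpha v(Z_\alpha)^2\|Z_\alpha(e_k)\|_\HS^2\le c_0 .
$$
Then for every $p\in[0,1]^n$ there is $\omega\in\{0,1\}^n$ with $\|Z_\alpha(\omega-p)\|\le1$ for all $\alpha$.
\end{theorem}

\begin{proof}
Replace a vector $z$ by $\left(\begin{smallmatrix}0&z^*\\z&0\end{smallmatrix}\right)$, and complex matrices by real ones of twice the size. We may then assume that all values are real symmetric matrices. Let $\Omega=\{y:\|Z_\alpha(y)\|<1\text{ for all }\alpha\}$. The hypotheses pass to subsets of the coordinates, and we may replace $Z_\alpha$ by $5Z_\alpha$ at the cost of decreasing $c_0$. So it suffices to find a sign vector in $5\Omega$. By Proposition~\ref{known}(b), it is enough to find a density on $\Omega$ with $\mathcal I_{kk}\le2$ for all $k$.

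In this proof only, let $F(a)=-\log(1-a^2)-a^2-a^4/2=\sum_{j\ge3}a^{2j}/j$, and
$$
P(y)=|y|^2/2+8\sum_\alpha\tr F(Z_\alpha(y)).
$$
We use the density proportional to $e^{-P}$, and write $\Ex$ for its expectation. It is even. Its extension by zero is $C^2$ because of the factors $\det(I-Z_\alpha^2)^8$, and integration by parts gives $\mathcal I_{kk}=\Ex\,\partial_k^2P$. Fix $\alpha$ and write $X=Z_\alpha(y)$, $H_k=Z_\alpha(e_k)$, $v=v(Z_\alpha)$. It remains to show that for each fixed symmetric $H$,
\begin{equation}\label{hess}
\Ex\,d^2(\tr F)(X)[H,H]\lesssim v^2\|H\|_\HS^2 .
\end{equation}

In an eigenbasis of $X$, this Hessian weights the square of the entry of $H$ belonging to the eigenvalues $a,b$ by
$$
F'[a,b]=\frac1{(1-a)(1-b)}+\frac1{(1+a)(1+b)}-2-2(a^2+ab+b^2)\ge0 .
$$
This is at most $C(a^4+b^4)$ times the sum of the two fractions. For $0\le s\le1$ put $R=(I-sX)^{-1}$ and $|Y|_s^2=\tr(Y^TRYR)\ge\|Y\|_\HS^2/4$. By evenness, \eqref{hess} follows from
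\begin{equation}\label{fourth}
\Ex|X^2H|_1^2\lesssim v^2\|H\|_\HS^2 .
\end{equation}

Let $s<1$. We check \eqref{curv} for $\mathcal W=e^{-P}R\otimes R$. Here
$$
-\partial_l\Gamma_k=\partial_k\partial_lP-s^2(H_kRH_lR\otimes I+I\otimes H_kRH_lR).
$$
Put $\tilde H_k=sR^{1/2}H_kR^{1/2}$, $\tilde u_k=\mathcal W^{1/2}u_k$ and $T_{abcd}=\sum_k\tilde H_k(a,b)\tilde u_k(c,d)$. The first tensor term contributes $-\sum T_{abcd}T_{acbd}$ to the left side of \eqref{curv}. This is at least
$$
-\sum T_{abcd}^2=-\sum_{k,l}\tr(\tilde H_k\tilde H_l)\langle\tilde u_k,\tilde u_l\rangle ,
$$
and the second tensor term obeys the same bound. Since $(1-sa)^{-1}(1-sb)^{-1}\le4(F'[a,b]+8)$, the matrix $(2\tr\tilde H_k\tilde H_l)$ is at most the Hessian of $8\tr F(X)$ plus $64vI$. The other terms of $P$ have Hessian at least $I$. So \eqref{curv} holds when $v\le1/128$.

Let $\beta_s=\|\Ex R\otimes R\|\ge1/4$. The minimizing constant $a$ in Proposition~\ref{known}(c) satisfies $\|a-\Ex\Phi\|_\HS^2\le4\Ex|\Phi-a|_s^2$. Hence
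\begin{equation}\label{poinc}
\Ex|\Phi|_s^2\lesssim\beta_s\Big(\|\Ex\Phi\|_\HS^2+\sum_k\Ex|\partial_k\Phi|_s^2\Big).
\end{equation}
For a constant matrix $Y$, this bounds $\Ex|XY|_s^2$ and $\Ex|YX|_s^2$ by $Cv\beta_s^2\|Y\|_\HS^2$. In the eigenbasis one sees that $|Y|_s^2\le4(\|Y\|_\HS^2+|XY|_s^2+|YX|_s^2)$. Thus $\beta_s\le4+Cv\beta_s^2$. As $\beta_0=1$ and $\beta_s$ is continuous on $[0,1)$, we get $\beta_s\le5$ if $c_0$ is small.

Now apply \eqref{poinc} to $\Phi=X^2H$, and again to each $\partial_k\Phi$, which has mean zero. The covariance of $y$ is at most $I$ by the Brascamp--Lieb inequality, so $\|\Ex X^2\|\le v$. Also $\sum_{k,l}\|H_kH_lH\|_\HS^2\le v^2\|H\|_\HS^2$. Therefore $\Ex|X^2H|_s^2\lesssim v^2\|H\|_\HS^2$. Fatou's lemma gives \eqref{fourth} as $s\to1$.
\end{proof}

\subsection{Results on Measures}

In this sub-section and the next, we fix a system with $m(\Lambda)\le\epsilon_0$. Put
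$$
\lambda=2^{-1/3},\qquad r_s=2^{-s/6},\qquad R_s=1/(2r_s),\qquad\gamma=1/400 .
$$

\paragraph{Cells.}
Let $\beta_a$ be the density of $a\sum_{i\ge0}\pm\lambda^i$ with independent fair signs. It is the convolution of the uniform densities on $[-2a\lambda^i,2a\lambda^i]$, $i=0,1,2$. So it has a bounded second derivative, it is positive in the interior of its support, and the support lies in $[-5a,5a]$. Also
\begin{equation}\label{refine}
\beta_a=\tfrac12\beta_{\lambda a}(\cdot-a)+\tfrac12\beta_{\lambda a}(\cdot+a).
\end{equation}
A \emph{cell} of width $a$ and centre $x$ is a probability density $\rho=\beta_a(\cdot-x)e^\zeta$ whose \emph{roughness}
$$
\Big(\int_{\operatorname{supp}\rho}a|\zeta'|^2+a^3|\zeta''|^2\Big)^{1/2}
$$
is at most $1$. Then $\rho\sim\beta_a(\cdot-x)$. Multiplying \eqref{refine} by $e^\zeta$ gives $\rho=p\rho^++(1-p)\rho^-$ with $0<p<1$. The \emph{children} $\rho^\pm$ are cells of width $\lambda a$, with roughness at most $\lambda^{1/2}$ times that of $\rho$.

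A \emph{history of length $t$} is a family of cells $\rho^s_k$, $0\le s\le t$, $1\le k\le N$, with centres $x^s_k$. We require that $\rho^0_k=\beta_1$, that $\rho^s_k$ has width between $r_{s+1}$ and $r_{s-1}$, and that the supports decrease with $s$. In particular $|x^t_k-x^s_k|\le6r_s$ for $s\le t$. For an $N$-tuple $\sigma$ of real functions we define
$$
E[\sigma](\phi,\psi)=\sum_k\int\phi_k\overline{\psi_k}\,\sigma_k .
$$
We put $\sigma^s=\rho^{s+1}-\rho^s$ and $J_s=E[\rho^s]$. Each $J_s$ is an inner product on $V$, with norm $\|\cdot\|_s$. The Fourier transform of $\beta_1$ vanishes at the nonzero integers, so $J_0$ is translation invariant.

\paragraph{Windows.}
Represent the elements $n\in\Lambda$, in increasing order, by consecutive segments of lengths $m_n$ in $[0,\epsilon_0]$. Let $I$ be an interval containing at least two elements of $\Lambda$, with $2^{-j}\le m(I)<2^{1-j}$. Enlarge the union of their segments to the smallest segment with endpoints in $2^{-j(1+2\gamma)}\Z$. The elements whose segments lie inside it form the \emph{window} $W(I)$. It consists of consecutive elements of $\Lambda$, and
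\begin{equation}\label{cover}
I\cap\Lambda\subseteq W(I),\qquad m(W(I))\le(1+2m(I)^{2\gamma})\,m(I).
\end{equation}
The set $\Lambda$ itself is a window. Each $j$ gives $\lesssim2^{j(1+4\gamma)}$ windows, so
\begin{equation}\label{count}
\sum_Wm(W)^{7/5}\lesssim\epsilon_0^{1/3}.
\end{equation}

The following objects depend on a window $W$, which we omit from the notation. Let
$$
w=m(W),\qquad\eta=w^{1/10},\qquad\theta=w^{2\gamma}.
$$
Choose a \emph{median} $n_W\in W$, so that the elements of $W$ on either side of it have mass at most $w/2$. When working in $V_W$ we multiply all functions by $e^{-2\pi in_Wx}$, so that $n_W=0$. This changes neither the forms $E[\sigma]$ nor the moduli of function values. Define
$$
\delta_s^2=\sum_{n\in W\setminus\{0\}}m_n\min\{r_s|n|,(r_s|n|)^{-1}\}^{1/4}.
$$
Then $\delta_s>0$, and
\begin{equation}\label{delta}
\sum_{s\ge0}\delta_s^2\lesssim w,\qquad(r_t/r_s)^{1/8}\le\delta_s/\delta_t\le(r_s/r_t)^{1/8}\quad(s\le t).
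\end{equation}

Divide $[R_s,1.1R_s]$ into $\lceil1/\theta\rceil$ equal intervals. Let $[b_s',b_s]$ be one for which $\{n\in W:b_s'\le|n|\le b_s\}$ has least mass. Put
$$
\cC_s=V_{W\cap[-b_s,b_s]},\qquad B_s^\pm=W\cap\pm[b_{s-1}',b_s]\quad(s\ge1).
$$
The spaces $\cC_s$ increase, and $\cC_0$ consists of constant functions. Each $B_s^\pm$ is the intersection of $\Lambda$ with an interval of length at most $R_s$. Since the ranges $[R_s,1.1R_s]$ are disjoint,
\begin{equation}\label{blocks}
m(B_s^\pm)\le w/2,\qquad m(B_s^\pm)\lesssim\delta_s^2,\qquad m_{n_W}+\sum_{s\ge1}\sum_\pm m(B_s^\pm)\le(1+2\theta)w .
\end{equation}
Finally, let $f^k_s\in\cC_s$ be the reproducing kernel at the $k$-th centre:
$$
\phi_k(x^s_k)=J_s(\phi,f^k_s),\qquad\phi\in\cC_s .
$$

\begin{definition}
A history of length $t$ is \textbf{admissible} if the following hold for all $k$ and all windows.
\begin{enumerate}
\item[(i)] For $s\le t$ and $\phi\in V$, $\sum_l\int\phi_l\rho^s_l=0$.
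\item[(ii)] For $s\le t$ and every interval $I$ of length at most $R_s$,
$$
|\phi_k(x^s_k)|^2\le(1+m(I)^\gamma)\,m(I)\,\|\phi\|_s^2,\qquad\phi\in V_I .
$$
\item[(iii)] For $s<t$ and $\phi,\psi\in V_W$, both $E=E[\sigma^s]$ and $E=E[r_s\partial\sigma^s]$ satisfy
$$
|E(\phi,\psi)|\le\eta\|\phi\|_s\|\psi\|_s,\qquad|E(\phi,f^k_s)|\le\eta\delta_s\|\phi\|_s,\qquad|E(f^k_s,f^k_s)|\le\eta\delta_s^2 .
$$
\item[(iv)] For $1\le s\le t$, the increment $g^k_s=f^k_s-f^k_{s-1}$ satisfies $\|g^k_s\|_s\le C_1\delta_s$, and
$$
\|f^k_s\|_s^2\le\|f^k_{s-1}\|_{s-1}^2+(1+(w/2)^\gamma)\sum_\pm m(B_s^\pm)+\theta\delta_s^2 .
$$
\end{enumerate}
\end{definition}

The constant $C_1$ is fixed in the proof of Lemma~\ref{update}. If $I$ contains at most one frequency, (ii) always holds by \eqref{atom}. Hence the history of length $0$ is admissible.

Until the end of Sub-section~\ref{kernels} we fix an admissible history of length $t$. We drop the index $t$ from $r_t$, $\delta_t$, $x_k^t$, $\rho^t_k$, $f^k_t$ and $\|\cdot\|_t$. Let $I_k=[x_k-6r,x_k+6r]$, which contains the support of $\rho_k$, and put
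$$
|\phi|_k^2=\frac1r\int_{I_k}|\phi_k|^2,\qquad[\sigma_k]_j^2=\sum_{i=0}^jr^{2i+1}\int|\partial^i\sigma_k|^2,\qquad[\sigma]_j^2=\sum_k[\sigma_k]_j^2 .
$$

\begin{lemma}\label{shift}
For $\phi\in V$ the following hold.
\begin{enumerate}
\item[\rm(a)] $(r/r_s)^{1/100}\|\phi\|\le\|\phi\|_s\le(r_s/r)^{1/100}\|\phi\|$ for $s\le t$.
\item[\rm(b)] $\|\tau_u\phi\|\lesssim(1+|u|/r)\|\phi\|$. Hence, if $b(\xi)=\int\kappa(u)e^{2\pi iu\xi}du$, then $\|b(D)\|\lesssim\int|\kappa(u)|(1+|u|/r)\,du$.
\item[\rm(c)] $\sum_k|\phi|_k^2\lesssim\|\phi\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (iii) for $W=\Lambda$, since $\eta$ is small. Integration by parts and the invariance of $J_0$ give
\begin{equation}\label{skew}
J_t(\partial\phi,\psi)+J_t(\phi,\partial\psi)=-\sum_{s<t}r_s^{-1}E[r_s\partial\sigma^s](\phi,\psi).
\end{equation}
By (iii) and (a), the right side is $\mathcal O(r^{-1}\|\phi\|\|\psi\|)$. Gronwall's inequality gives $\|\tau_u\|\lesssim1$ for $|u|\le2r$. For larger $|u|$, apply this at a time $s$ with $r_s\le|u|\le2r_s$, or use the invariance of $J_0$ if $|u|\ge1$, and then use (a). This proves (b). Part (c) follows because $\rho_k\gtrsim1/r$ on $[x_k-r,x_k+r]$, and six translates of this interval cover $I_k$.
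\end{proof}

Call $b$ \emph{regular at time $s$} if $\xi\mapsto b(\xi/r_s)$ is supported in an interval of length $\lesssim1$ and has $C^3$ norm $\lesssim1$. By (b), applied at time $s$, the operator $b(D)$ is then bounded for $\|\cdot\|_s$ by an absolute constant.

For a window $W$, let $\cE$ be a $J_t$-orthonormal basis of $V_W$, and $\cE_s$ a $J_s$-orthonormal basis of $\cC_s$. Let $B=r\partial(1+r\partial)^{-2}$.

\begin{lemma}\label{flat}
For every window and every $k$ the following hold. Only the constants in {\rm(d)} depend on $C_1$.
\begin{enumerate}
\item[\rm(a)] $r_s|\partial\phi_k(x)|\lesssim\delta_s\|\phi\|_s$ for $s\le t$, $\phi\in\cC_s$, $x\in I_k$. Hence $\sum_{e\in\cE_s}|r_s\partial e|_k^2\lesssim\delta_s^2$.
\item[\rm(b)] $\sum_{e\in\cE}|e|_k^2\lesssim w$ and $\sum_{e\in\cE}|Be|_k^2\lesssim\delta^2$.
\item[\rm(c)] $\|r\partial\phi\|\lesssim\|\phi\|$ on $\cC_t$. Also $\sum_l|\ell(f^l)|^2\lesssim\|\ell\|^2$ for every linear or conjugate linear functional $\ell$ on $\cC_t$.
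\item[\rm(d)] $\|f^k\|^2\lesssim w$ and $\|r\partial f^k\|\lesssim\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a smooth partition of unity on $1\le|\xi|\le1.1R_s$ with $\mathcal O(1)$ members for each $j\le s$. The members belonging to $j$ are regular at time $j$, and each is supported in an interval of length at most $R_j$ on which $|\xi|\sim R_j$. Such an interval meets $W$ in mass $\lesssim\delta_j^2$. For such a member $\chi$, apply (ii) at time $j$ to the translate of $\chi(D)\partial\phi$ by $x-x^j_k=\mathcal O(r_j)$. Summing, and using \eqref{delta} and Lemma~\ref{shift}(a), we obtain
$$
r_s|\partial\phi_k(x)|\lesssim\sum_{j\le s}(r_s/r_j)\,\delta_j\|\phi\|_j\lesssim\delta_s\|\phi\|_s .
$$

(b) We rescale and translate so that $r=1$ and $x_k=0$. Let $\varpi$ be a fixed smooth, compactly supported function equal to $1$ on $I_k$. On $V_W$ consider the functionals
$$
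\ell_\xi(\phi)=\int\phi_k(x)\varpi(x)e^{-2\pi i\xi x}dx=(\hat\varpi(\xi-D)\phi)_k(0).
$$
Use a smooth partition of unity subordinate to the intervals $\Delta_j=[(j-1)/4,(j+1)/4]$. By (ii) and Lemma~\ref{shift}(b),
$$
\|\ell_\xi\|\lesssim\sum_{j\in\Z}(1+|\xi-j/4|)^{-2}\,m(\Delta_j\cap W)^{1/2}.
$$
Plancherel's theorem and the Cauchy--Schwarz inequality give $\sum_e|e|_k^2\le\int\|\ell_\xi\|^2d\xi\lesssim w$.

Next let $\chi$ be a smooth cutoff, equal to $1$ on $\Delta_0$ and supported in $[-1/2,1/2]$. The contribution of $B\chi(D)$ is $\lesssim\delta^2$ by (a). For $B(1-\chi(D))$, the argument just given yields the bound
$$
\sum_j(1+|j|)^{-2}\,m\big((\Delta_j\setminus\Delta_0)\cap W\big)\lesssim\delta^2 .
$$

(c) On $\cC_t$, the operator $r\partial$ agrees with a multiplier regular at time $t$. Since $|\phi_l(x_l)|\lesssim|\phi|_l+|r\partial\phi|_l$, Lemma~\ref{shift}(c) gives $\sum_l|J_t(\phi,f^l)|^2\lesssim\|\phi\|^2$ on $\cC_t$. This is the second assertion.

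(d) The first bound follows from (ii) and a partition of $[-b_t,b_t]$ into $\mathcal O(1)$ regular pieces. For the second, $\partial f^k=\sum_{s=1}^t\partial g^k_s$. By (c) at time $s$, (iv), \eqref{delta} and Lemma~\ref{shift}(a), we have $\|r\partial g^k_s\|\lesssim(r/r_s)^{1/2}\delta$.
\end{proof}

The next lemma cancels the error caused by replacing some cells by their children. Here the frequencies are not shifted. Let $\{1,\dots,N\}$ be the disjoint union of $\cA$ and $\cB$. We denote by $J_t^\cB$ the part of the sum defining $J_t$ that comes from $\cB$.

\begin{lemma}\label{correct}
Suppose that $J_t^\cB\ge J_t/4$ on $V$. There is a linear map $y\mapsto\sigma(y)$, from $\R^\cA$ to $N$-tuples of real functions with integral zero, with the following properties.
\begin{enumerate}
\item[\rm(a)] $\sigma_k(y)=y_k(\rho_k^+-\rho_k^-)$ for $k\in\cA$. For $l\in\cB$, the support of $\sigma_l(y)$ lies in that of $\rho_l$, at distance $\gtrsim r$ from its endpoints.
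\item[\rm(b)] $\sum_k\int\phi_k\sigma_k(y)=0$ for all $\phi\in V$.
\item[\rm(c)] $[\sigma(y)]_2\lesssim|y|$, and $\sum_{k\in\cA}[\sigma_l(e_k)]_2^2\lesssim\epsilon_0$ for each $l\in\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $V$ is closed under conjugation, we may work with its real valued elements. Let $S_l$ and $S_l'$ be obtained from the support of $\rho_l$ by removing lengths $\alpha r$ and $2\alpha r$ at both ends. Outside $S_l'$ we have $\rho_l\lesssim\alpha/r$. By Lemma~\ref{shift}(c), we can fix an absolute $\alpha>0$ so that
\begin{equation}\label{middle}
\sum_{l\in\cB}\int_{S_l'}|\phi_l|^2\rho_l\ge\|\phi\|^2/8 .
\end{equation}
Let $U_l\psi$ be the component of $\psi_l$ orthogonal to the quadratic polynomials in $L^2(S_l,dx/r)$, and let $U\psi=(U_l\psi)_{l\in\cB}$. Let $q_k(\psi)$ be the distance from $\psi_k$ to the quadratic polynomials in $L^2(I_k,dx/r)$.

Let $K$ be convolution with the dilate by $r$ of a fixed smooth probability density supported in $(0,\alpha/3)$. Put $P=(1-K)^3$ and $P_1=(r\partial)^3(1+r\partial)^{-3}$. As $P$ annihilates quadratic polynomials, \eqref{middle} gives $\|P\psi\|\lesssim\|U\psi\|$. Both symbols have a triple zero at $0$ and no other real zero. Their quotient, as a function of $r\xi$, is $1$ plus a fixed function in the Sobolev space $H^2(\R)$. Lemma~\ref{shift}(b) therefore gives
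$$
\|P_1\psi\|\lesssim\|P\psi\|\lesssim\|U\psi\| .
$$
In particular $U$ is injective, because $0\notin\Lambda$.

If $z\in L^2(I_k)$ is orthogonal to the quadratic polynomials, it has a third primitive $\Gamma$ supported in $I_k$, and
$$
\int\psi_kz=-r^{-3}\int(P_1\psi)_k\,(1-r\partial)^3\Gamma .
$$
Hence $q_k(\psi)\lesssim|P_1\psi|_k$. We also have $\|U_l\psi\|\le q_l(\psi)$. Lemma~\ref{shift}(c), and Lemma~\ref{flat}(b) for $W=\Lambda$, now yield
\begin{equation}\label{lever}
\sum_kq_k(\psi)^2\lesssim\|U\psi\|^2,\qquad\|U_lU^{-1}\|_\HS^2\lesssim\epsilon_0 ,
\end{equation}
where $U^{-1}$ is defined on the range of $U$.

For $k\in\cA$, let $d_k=\rho_k^+-\rho_k^-$. Then $[d_k]_2\lesssim1$, and $d_k''$ is orthogonal to the quadratic polynomials. By \eqref{lever}, the functional $\psi\mapsto-r^2\sum_ky_k\int\psi_kd_k''$ is bounded by $C|y|\,\|U\psi\|$. So it equals $\langle U\psi,z\rangle$ for a unique $z=z(y)$ in the range of $U$, and $\|z\|\lesssim|y|$.

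For $l\in\cB$, the function $z_l$ is orthogonal to the quadratic polynomials. Hence $r^3\sigma_l''=z_l$ has a solution supported in $S_l$ with integral zero, and $[\sigma_l]_2\lesssim\|z_l\|$. Since $z_l=U_lU^{-1}z$, part (c) follows from \eqref{lever}. By construction $\sum_k\int\psi_k''\sigma_k=0$ for all $\psi\in V$. As $\partial^2$ maps $V$ onto itself, this is (b).
\end{proof}

\subsection{Results on Kernels}\label{kernels}

We first estimate the cost of imposing (iii) at time $t$. Let $\mathcal K$ be the real Hilbert space, with norm $[\cdot]_1$, of the tuples $\sigma$ for which $\sigma_l$ is supported in $I_l$ and has integral zero. For a window $W$, define linear maps on $\mathcal K$ by
$$
Z^0(\sigma)=E[\sigma],\qquad Z^1_k(\sigma)=E[\sigma](\cdot,f^k)/\delta,\qquad Z^2_k(\sigma)=E[\sigma](f^k,f^k)/\delta^2 .
$$
Their values are, respectively, Hermitian operators on $(V_W,J_t)$, functionals on that space, and numbers.

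\begin{lemma}\label{variance}
Each of these maps has $v(Z)\lesssim w$. Moreover,
$$
\|Z^0(\sigma)\|_\HS^2+\sum_k\|Z^1_k(\sigma)\|^2+\sum_k|Z^2_k(\sigma)|^2\lesssim[\sigma]_1^2 .
$$
\end{lemma}

\begin{proof}
Write $E=E[\sigma]$. We use Lemma~\ref{shift}(c) without further mention. Note that if a functional on $\mathcal K$ is bounded by $\sum_la_l[\sigma_l]_1$, then the sum of its squared moduli over an orthonormal basis is $\lesssim\sum_la_l^2$.

\emph{The map $Z^0$.} Since $|\sigma_l|\lesssim[\sigma_l]_1/r$, we have $|E(\phi,\psi)|\lesssim\sum_l[\sigma_l]_1|\phi|_l|\psi|_l$. By Lemma~\ref{flat}(b),
$$
\|E\|_\HS^2\lesssim\sum_{e\in\cE}\sum_l[\sigma_l]_1^2|e|_l^2\lesssim w[\sigma]_1^2 .
$$
Likewise, the sum of $\|E(\cdot,\psi)\|^2$ over an orthonormal basis of $\mathcal K$ is $\lesssim\sum_{e,l}|e|_l^2|\psi|_l^2\lesssim w\|\psi\|^2$.

\emph{The maps $Z^1_k$.} For $f\in\cC_t$ put $a_l=\int\overline{f_l}\sigma_l$. Then $|a_l|\lesssim[\sigma_l]_1|r\partial f|_l$. Write $E(\phi,f)=E'(\phi,f)+E''(\phi,f)$, where
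$$
E'(\phi,f)=\sum_l\int\phi_l(\overline{f_l}\sigma_l-a_l\rho_l),\qquad E''(\phi,f)=\sum_la_l\int\phi_l\rho_l .
$$
The function $\overline{f_l}\sigma_l-a_l\rho_l$ has a primitive $\Gamma$ supported in $I_l$. The $l$-th term of $E'$ equals $-r^{-1}\int(B\phi)_l(1-r\partial)^2\Gamma$. Therefore
$$
|E'(\phi,f)|\lesssim\sum_l[\sigma_l]_1|B\phi|_l(|f|_l+|r\partial f|_l),\qquad|E''(\phi,f)|\lesssim\sum_l[\sigma_l]_1|\phi|_l|r\partial f|_l .
$$
Take $f=f^k$ and let $\phi$ run over $\cE$. Lemma~\ref{flat}(b)--(d) give
$$
\delta^2v(Z^1_k)\lesssim\delta^2\|f^k\|^2+w\|r\partial f^k\|^2\lesssim w\delta^2 .
$$
By Lemma~\ref{flat}(c), $\sum_k\|E(\cdot,f^k)\|^2$ is at most a constant times the squared Hilbert--Schmidt norm of $E$ on $V_W\times\cC_t$. For $E'$ and $E''$, these squared norms are at most constant multiples of
$$
\sum_{e\in\cE}\sum_l[\sigma_l]_1^2|Be|_l^2\qquad\text{and}\qquad\sum_{e\in\cE_t}\sum_l[\sigma_l]_1^2|r\partial e|_l^2 ,
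$$
respectively. Both are $\lesssim\delta^2[\sigma]_1^2$ by Lemma~\ref{flat}(a),(b).

\emph{The maps $Z^2_k$.} Let $\Gamma_l$ be the compactly supported primitive of $\sigma_l$, and put $A(g,f)=\sum_l\int\partial g_l\,\overline{f_l}\,\Gamma_l$. Then
$$
E(f^k,f^k)=-2\operatorname{Re}\sum_{s=1}^tA(g^k_s,f^k),\qquad|A(g,f)|\lesssim\sum_l[\sigma_l]_1|r\partial g|_l|f|_l .
$$
By Lemma~\ref{flat}(a) and (iv), $|r\partial g^k_s|_l\lesssim(r/r_s)\delta_s^2$. By \eqref{delta}, $\sum_s(r/r_s)\delta_s^2\lesssim\delta^2$. Hence $v(Z^2_k)\lesssim\|f^k\|^2\lesssim w$. Finally, expand $g^k_s$ in the basis $\cE_s$ and use Lemma~\ref{flat}(c),(a):
$$
\sum_k|A(g^k_s,f^k)|^2\lesssim\delta_s^2\sum_{e\in\cE_s}\sum_k|A(e,f^k)|^2\lesssim\delta_s^2\sum_{e\in\cE_s}\sum_l[\sigma_l]_1^2|r\partial e|_l^2\lesssim(r/r_s)^2\delta_s^4[\sigma]_1^2 .
$$
Taking square roots and summing over $s$ completes the proof.
\end{proof}

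The following lemma is the reason that nothing accumulates over the scales.

\begin{lemma}\label{update}
Suppose that the history is extended to length $t+1$, and that {\rm(iii)} holds for $s=t$. Then {\rm(ii)} and {\rm(iv)} hold for $s=t+1$.
\end{lemma}

\begin{proof}
Fix $k$ and a window $W$. In this proof only, write $J=J_{t+1}$, $f=f^k_t$, $f_s=f^k_s$ and $x'=x_k^{t+1}\in I_k$. By (iii), $\|\cdot\|_{t+1}\sim\|\cdot\|$.

\emph{Step 1: translations are almost unitary.} For $s\le t$ define a norm on $V_W$ by
$$
\tn\phi_s=\inf_{a\in\mathbb C}\big(|a|\delta_s+\|\phi-af_s\|_s\big),
$$
and write $\tn\cdot=\tn\cdot_t$. Thus $\tn\phi\le\|\phi\|$ and $\tn f\le\delta$. The three inequalities in (iii) give $|E(\phi,\psi)|\le\eta\tn\phi_s\tn\psi_s$.

By (iv), \eqref{delta} and Lemma~\ref{shift}(a), $\|f-f_s\|_s\lesssim(r_s/r)^{1/4}\delta$. Hence $\tn\phi_s\lesssim(r_s/r)^{1/4}\tn\phi$. Identity \eqref{skew} at time $t+1$ now gives
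$$
|J(\partial\phi,\psi)+J(\phi,\partial\psi)|\lesssim\eta\sum_{s\le t}r_s^{-1}(r_s/r)^{1/2}\tn\phi\,\tn\psi\lesssim\eta r^{-1}\tn\phi\,\tn\psi .
$$
By Lemma~\ref{flat}(d) and Lemma~\ref{shift}(b), $\|\tau_uf-f\|\lesssim(1+|u|/r)^2\delta$. So $\tn{\tau_u\phi}\lesssim(1+|u|/r)^2\tn\phi$. Integrating the derivative of $v\mapsto J(\tau_v\phi,\tau_{v-u}\psi)$, we obtain
\begin{equation}\label{unitary}
|J(\tau_u\phi,\psi)-J(\phi,\tau_{-u}\psi)|\lesssim\eta(1+|u|/r)^5\tn\phi\,\tn\psi .
\end{equation}

\emph{Step 2: changing the measure and the centre.} Let $f^*\in\cC_t$ satisfy $\phi_k(x')=J(\phi,f^*)$ for $\phi\in\cC_t$. Then
$$
J(\phi,f^*-f)=\phi_k(x')-\phi_k(x_k)-E[\sigma^t](\phi,f).
$$
By Lemma~\ref{flat}(a) and (iii),
\begin{equation}\label{move}
\|f^*-f\|_{t+1}\lesssim\delta ,
\end{equation}
with a constant independent of $C_1$. In particular $\tn{f^*}\lesssim\delta$. With $u=x'-x_k$, the reproducing properties give
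$$
J(f^*,\tau_{-u}f)=\|f\|^2,\qquad J(\tau_uf^*,f)=\|f^*\|_{t+1}^2+E[\sigma^t](\tau_uf^*,f).
$$
Therefore \eqref{unitary} and (iii) imply
\begin{equation}\label{same}
\|f^*\|_{t+1}^2=\|f\|^2+\mathcal O(\eta\delta^2).
\end{equation}

\emph{Step 3: adding the new frequencies.} Assume for now that (ii) holds at time $t+1$ for all intervals of mass at most $w/2$. Choose smooth real functions $\chi_0,\chi_+,\chi_-$ with sum $1$ on $[-b_{t+1},b_{t+1}]$. We take $\chi_0$ supported in $[-b_t,b_t]$ and $\chi_\pm$ supported in $\pm[b_t',2R_t]$, with $j$-th derivatives $\lesssim(r/\theta)^j$ for $j\le7$. We use the same letters for the multipliers. By Lemma~\ref{shift}(b), their norms are $\lesssim\theta^{-3}$. Integrating \eqref{unitary} against their kernels shows that each of them satisfies
\begin{equation}\label{adjoint}
|J(\chi\phi,\psi)-J(\phi,\chi\psi)|\lesssim\theta^{-7}\eta\tn\phi\,\tn\psi .
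\end{equation}
Put $\eta'=\theta^{-10}\eta=\theta^{10}$.

Let $\phi\in\cC_{t+1}$ be $J$-orthogonal to $\cC_t$, with $\|\phi\|_{t+1}=1$. Both $\chi_0\phi$ and $\chi_0f^*$ lie in $\cC_t$. So \eqref{adjoint} gives
$$
|(\chi_0\phi)_k(x')|=|J(\chi_0\phi,f^*)|\lesssim\eta'\delta .
$$
Further, $(\chi_+^2+\chi_-^2)\phi=(1-\chi_0)^2\phi$ differs from $\phi$ by an element of $\cC_t$. By \eqref{adjoint} again,
$$
\|\chi_+\phi\|_{t+1}^2+\|\chi_-\phi\|_{t+1}^2=1+\mathcal O(\eta').
$$
The function $\chi_\pm\phi$ has its frequencies in $B^\pm_{t+1}$, so our assumption applies to it. Let
$$
L=(1+(w/2)^\gamma)\sum_\pm m(B^\pm_{t+1})\lesssim\delta^2 .
$$
The Cauchy--Schwarz inequality gives $|\phi_k(x')|\le(1+C\eta')L^{1/2}+C\eta'\delta$. Now $f_{t+1}-f^*$ is the reproducing kernel of the orthogonal complement of $\cC_t$ in $\cC_{t+1}$. Hence
\begin{equation}\label{add}
\|f_{t+1}\|_{t+1}^2-\|f^*\|_{t+1}^2=\|f_{t+1}-f^*\|_{t+1}^2\le L+\mathcal O(\eta'\delta^2).
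\end{equation}
If $\epsilon_0$ is small, depending on $C_1$, the error terms in \eqref{same} and \eqref{add} total at most $\theta\delta_{t+1}^2$. This gives the second inequality of (iv). Also \eqref{move} and \eqref{add} then give $\|f_{t+1}-f\|_{t+1}\le C\delta_{t+1}$, with $C$ independent of $C_1$. We take $C_1$ to be this $C$.

\emph{Step 4: induction on the mass.} We prove (ii) at time $t+1$ by induction on $a=m(I)$, which takes finitely many values. We may assume that $I$ contains at least two frequencies. Let $W=W(I)$. By \eqref{cover}, $w/2<a$. So the assumption of Step 3 holds, and (iv) holds for $W$ up to time $t+1$.

The inequality $w/2<a$ also forces $I$ to contain the median of $W$. As $I$ has length at most $R_{t+1}\le b_{t+1}$, it follows that $V_I\subseteq\cC_{t+1}$. We sum (iv) over $s$, starting from $\|f_0\|_0^2\le m_{n_W}$. By \eqref{cover}, \eqref{delta} and \eqref{blocks},
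$$
\|f_{t+1}\|_{t+1}^2\le(1+(w/2)^\gamma)(1+C\theta)w\le(1+2^{-\gamma}a^\gamma+Ca^{2\gamma})\,a\le(1+a^\gamma)\,a ,
$$
since $a\le\epsilon_0$. This proves (ii). The assumption of Step 3 now holds for every window, and (iv) follows.
\end{proof}

\subsection{Results on Representations}

Let $m_\mu(\pi)$ denote the multiplicity of the weight $\mu$ in $\pi$. Let $a(\pi)$ be the largest coefficient of the highest weight of $\pi$ in the basis of fundamental weights.

\begin{lemma}\label{zero}
Let $G$ be semisimple with trivial centre, and let $S$ be a finite nonempty set of nontrivial irreducible representations. Put $M=\sum_Sd_\pi^2$, $u=\sum_Sm_0(\pi)d_\pi$ and $A=\max_Sa(\pi)$. Then
$$
u\log(2A\dim G)\le C_GM ,
$$
and $C_G$ is absolute if $G$ is simple.
\end{lemma}

\begin{proof}
First let $G$ be simple, of rank $n$ and with Coxeter number $h$, so that $n<h\le4n$. By \cite[Ch.~VI, \S1.11, Proposition 33]{Bou}, a Coxeter element splits the roots into $n$ orbits of size $h$. The orbits have linearly independent representatives, the $i$-th being conjugate under the Weyl group to the simple root $\alpha_i$. In particular, the roots are partitioned into $h$ linearly independent sets of size $n$. We claim that for $\pi$ nontrivial,
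\begin{equation}\label{lie}
m_0(\pi)\le d_\pi/h,\qquad m_0(\pi)\le C^nd_\pi^{1-1/h},\qquad d_\pi\ge(a(\pi)/h)^n .
\end{equation}

No nonzero vector of weight zero is killed by all simple root operators. So $m_0\le\sum_im_{\alpha_i}$, while $h\sum_im_{\alpha_i}=\sum_\alpha m_\alpha\le d_\pi$. This gives the first bound.

On a maximal torus, Weyl's formula bounds the character by $|\mathsf W|\prod_\alpha|1-e^\alpha|^{-1/2}$. Here $\mathsf W$ is the Weyl group and the product is over all roots. The character is also bounded by $d_\pi$. We take the geometric mean of these bounds with weights $1/h$ and $1-1/h$, and integrate over the torus. H\"older's inequality for the $h$ independent sets gives
$$
m_0\le d_\pi^{1-1/h}|\mathsf W|^{1/h}\Big(\int_0^1|1-e^{2\pi ix}|^{-1/2}dx\Big)^n ,
$$
which is the second bound.

The third follows from Weyl's dimension formula. Each simple coroot occurs in at least $n$ positive coroots, and all coroots have height less than $h$.

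If $\log A\le C'n$, the first bound in \eqref{lie} proves the lemma. Otherwise, with $C'$ large, we have $2h\le A^{1/4}$, and the third bound gives $M\ge A^n$. It also shows that at most $(2h)^nD$ representations have degree at most $D$. Splitting $S$ at $D=A^{n/6}$, we get
$$
u\le(2h)^nD^3+C^nD^{-1/h}M\le(A^{-1/4}+C^nA^{-1/24})M\lesssim A^{-1/48}M .
$$
This proves the lemma for simple $G$.

In general $G$ is a product of simple groups. Apply \eqref{lie} to the factors, allowing all constants to depend on $G$. Then $m_0(\pi)\lesssim d_\pi^{1-c}$ and $A\lesssim M$, and the number of representations of degree at most $D$ is bounded by a polynomial in $D$. Splitting at a small power of $M$ gives $u\lesssim M^{1-c'}$, which suffices.
\end{proof}

\section{Proofs of the Main Results}\label{proofs}

We begin with the theorem on circles.

\medskip\noindent\textit{Proof of Theorem~\ref{circles}.}
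We construct an infinite admissible history. At each even time $t$, all cells will have width $r_t$ and roughness at most $1/2$.

We first describe one step. Suppose that the history is admissible up to time $t$, and that $\cA,\cB$ is a partition with $J_t^\cB\ge J_t/4$. Let $\sigma(y)$ be given by Lemma~\ref{correct}. Write $\rho_k=p_k\rho_k^++(1-p_k)\rho_k^-$ for $k\in\cA$. For $\omega\in\{0,1\}^\cA$ put
$$
\rho^{t+1}=\rho^t+\sigma(\omega-p).
$$
Then (i) holds at time $t+1$, and each cell in $\cA$ has been replaced by one of its children. For $l\in\cB$, we have $\rho_l\gtrsim1/r$ on the support of $\sigma_l$. So there is $c_1>0$ with the following property: if $[\sigma_l]_2\le c_1$, then $|\sigma_l|\le\rho_l/100$, and adding $\log(1+\sigma_l/\rho_l)$ to the exponent $\zeta$ increases the roughness by at most $1/20$.

We apply Theorem~\ref{round} to the following maps of $y$:
\begin{itemize}
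\item $\sigma_l(y)/c_1$ with the norm $[\cdot]_2$, for $l\in\cB$;
\item $Z(\sigma(y))/\eta$ and $Z(r\partial\sigma(y))/\eta$, for every window and every map $Z$ of Lemma~\ref{variance}.
\end{itemize}
By Lemma~\ref{correct}(c), the maps of the first type have $v\lesssim\epsilon_0$, and they contribute $\lesssim\epsilon_0^2$ to the sum in Theorem~\ref{round}. By Lemma~\ref{variance}, the maps belonging to a window have $v\lesssim w/\eta^2=w^{4/5}$. Together they contribute $\lesssim w^{8/5}\eta^{-2}=w^{7/5}$. In view of \eqref{count}, Theorem~\ref{round} applies if $\epsilon_0$ is small. It provides $\omega$ for which $[\sigma_l]_2\le c_1$ for all $l\in\cB$, and (iii) holds for $s=t$. Provided that the roughness stays below $1$, Lemma~\ref{update} shows that the extended history is admissible.

Now let $t$ be even. The terms of $J_t$ define positive operators $H_k$ on $(V,J_t)$ with $\sum_kH_k=I$. By Lemma~\ref{flat}(b), $\tr H_k\lesssim\epsilon_0$. Thus $\|\sum H_k^2\|\lesssim\epsilon_0$, and the nonnegative matrix $(\tr H_kH_l)$ has row sums $\lesssim\epsilon_0$. Apply Theorem~\ref{round} to the single map $y\mapsto6\sum y_kH_k$, with all $p_k=1/2$. This gives a partition with $J_t^\cA\ge J_t/3$ and $J_t^\cB\ge J_t/3$.

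Make one step with this partition. By (iii) for $W=\Lambda$, and since $|\sigma_l|\le\rho_l/100$ on $\cB$,
$$
J_{t+1}^\cA\ge(\tfrac13-\eta-\tfrac1{100})J_t\ge J_{t+1}/4 .
$$
So we can make a second step with $\cA$ and $\cB$ interchanged. The roughness never exceeds $0.55$. At time $t+2$ all widths equal $r_{t+2}$, and the roughness is at most $\lambda^{1/2}/2+1/20<1/2$. This completes the induction.

The supports of $\rho^t_k$ shrink to points $x_k$. Letting $t\to\infty$ in (i) proves the theorem. \qed

\medskip
In the next proof, fresh nodes are used at each scale. This is where the logarithm is lost.

\medskip\noindent\textit{Proof of Proposition~\ref{crude}.}
Let $\Omega_j=G\times\{X\in\mathfrak g:|X|\le2^{-j}\}$, and put $\nabla\phi(g,X)=\phi(ge^X)-\phi(g)$. The map $\nabla$ is injective on $U$ for each $j$. The group acts on $\Omega_j$ by $(g,X)\mapsto(gy,\mathrm{Ad}(y^{-1})X)$. Under any invariant probability measure, both endpoints $g$ and $ge^X$ have distribution $\mu^*$.

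The theorem of Kiefer and Wolfowitz \cite{KW} provides a probability measure $\xi_j$ on $\Omega_j$ with $\sup|\nabla\phi|^2\le u\int|\nabla\phi|^2d\xi_j$ for $\phi\in U$. By averaging, we may take $\xi_j$ invariant. Let $\nu_0'$ be an invariant probability measure on $\Omega_0$ under which the endpoints are independent. Define $\nu_j=\frac34\nu_j'+\frac14\xi_j$. Let $\nu_{j+1}'$ be obtained from $\nu_j$ by replacing $(g,X)$ by $(g,X/2)$ or $(ge^{X/2},X/2)$ with equal probability. The norms $n_j(\phi)=\int|\nabla\phi|\,d\nu_j$ satisfy
\begin{equation}\label{chain}
\|\phi\|_1\le\tfrac43n_0(\phi),\qquad n_j(\phi)\le\tfrac83n_{j+1}(\phi).
\end{equation}

Consider the functions $s_1\nabla\phi(g,X)+s_2\psi(g)+s_3\chi(ge^X)$ on $\Omega_j\times\{\pm1\}^3$, where $\phi,\psi,\chi\in U$. By \eqref{nik}, Proposition~\ref{known}(d) applies to them with $H=6u$. The number of sampling points is necessarily at least $u$. So we obtain $\sim u$ elements $\omega_{ji}=(g_{ji},X_{ji})\in\Omega_j$ with
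\begin{equation}\label{sample}
\sum_i|\nabla\phi(\omega_{ji})|\sim u\,n_j(\phi),\qquad\sum_i\big(|\phi(g_{ji})|+|\phi(g_{ji}e^{X_{ji}})|\big)\lesssim u\|\phi\|_1 .
\end{equation}
Denote the first sum by $S_j(\phi)$.

Let $q$ be a large absolute integer, and let $L=\lceil C\log(F\dim G)\rceil$. We attach $2q$ nodes to each $\omega_{ji}=(g,X)$ with $j\le L$.
\begin{itemize}
\item For $j<L$, we put $q-a_{ji}$ nodes at $g$ and $q+a_{ji}$ at $ge^X$, where $a_{ji}\in[-q,q]$ is an integer.
\item For $j=L$, we put all of them at $g\exp((\frac12+\frac{a_{Li}}{2q})X)$, where $a_{Li}\in[-q,q]$ is real.
\end{itemize}
The sum of $\phi$ over all these nodes is
$$
\ell_0(\phi)+\sum_{j,i}a_{ji}\nabla\phi(\omega_{ji})+R_a(\phi).
$$
Here $\ell_0(\phi)=q\sum_{j,i}(\phi(g_{ji})+\phi(g_{ji}e^{X_{ji}}))$, and the remainder $R_a$ depends continuously on $a=(a_{Li})$ alone.

Expanding $X_{Li}$ in an orthonormal basis of $\mathfrak g$ and using \eqref{sample}, we get
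$$
\sum_i|X_{Li}^n\phi(g_{Li})|\lesssim u(2^{-L}F\dim G)^n\|\phi\|_1 .
$$
Taylor's formula and \eqref{chain} then show that, by the choice of $L$,
\begin{equation}\label{rem}
|R_a(\phi)|\le Cq(2/3)^L(F\dim G)^2S_L(\phi)\le(q/2)S_L(\phi).
\end{equation}

Let $N_2$ be the number of nodes not yet used. By the hypothesis on $N_1$, we have $|(\ell-\ell_0)(\phi)|\le(N_2/2)\|\phi\|_1$. By the Hahn--Banach theorem, $(\ell-\ell_0)(\phi)=N_2\int\phi z\,d\mu^*$ with $|z|\le1/2$. Apply Tchakaloff's theorem to the probability density $1+z-\int z\,d\mu^*$. This gives
$$
(\ell-\ell_0)(\phi)=\sum_ip_i\phi(y_i),\qquad p_i\ge0,\quad\sum_ip_i=N_2 .
$$

We now round the $p_i$. Let $(z_l)$ be the points given by Proposition~\ref{known}(d) for $U$. By \eqref{nik}, $\phi(y_i)=\sum_lv_{il}\phi(z_l)$ on $U$, with $\sum_lv_{il}^2\le2$. Apply Proposition~\ref{known}(a), with the observation from \cite{LSV}, to the vectors $(1,(v_{il})_l)$. We can thus round each $p_i$ to an adjacent integer so that $\sum p_i$ changes by $\mathcal O(1)$, and $\sum p_i\phi(y_i)$ changes by $\lesssim\sum_l|\phi(z_l)|\lesssim u\|\phi\|_1$. We add or delete $\mathcal O(1)$ nodes to have exactly $N_2$. By \eqref{nik}, the sum of $\phi$ over these $N_2$ nodes is $(\ell-\ell_0-e_0)(\phi)$, where $|e_0(\phi)|\lesssim u\|\phi\|_1$. The constant does not depend on $q$.

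By \eqref{chain} and \eqref{sample}, we can fix $q$ so that $|e_0|\le(q/2)S_0$ and $S_j\le qS_{j+1}$. Suppose that $j<L$ and $|e_j|\le(q/2)S_j$. By the Hahn--Banach theorem, $e_j(\phi)$ is a combination of the $\nabla\phi(\omega_{ji})$ with coefficients in $[-q/2,q/2]$. Let $a_{ji}$ be the nearest integers. The remaining error satisfies $|e_{j+1}|\le S_j/2\le(q/2)S_{j+1}$.

Finally, by \eqref{rem}, for each $a$ in the cube $\max_i|a_i|\le q$ the set of $a'$ in that cube with
$$
\sum_ia_i'\nabla\phi(\omega_{Li})=e_L(\phi)-R_a(\phi),\qquad\phi\in U,
$$
is nonempty and convex. This correspondence has a closed graph, so it has a fixed point by Kakutani's theorem. For that $a$, the sum of $\phi$ over all $N_1$ nodes is $\ell(\phi)$. \qed

\medskip\noindent\textit{Proof of Theorem~\ref{groups}.}
We add the conjugate functions to $\Pi$ and remove the trivial representation. This at most doubles the dimension, which we now call $M$; we may assume $M\ge1$. We must find $N$ points over which every $\phi\in\Pi$ sums to zero.

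Let $T$ be a maximal torus. Write $\Pi=\bigoplus_\mu\Pi^\mu$, where $\mu$ runs over the characters of $T$, and $\phi(sg)=\mu(s)\phi(g)$ for $\phi\in\Pi^\mu$, $s\in T$. Each $\Pi^\mu$ is closed under right translations.

Apply Proposition~\ref{known}(d) to $\Pi$, and repeat the resulting points a bounded number of times. This gives $g_1,\dots,g_{N_0}$, with $2M/\epsilon_0\le N_0\lesssim M$, such that
\begin{equation}\label{frame}
\sum_{k\le N_0}|\phi(g_k)|^2\ge\tfrac12N_0\|\phi\|_2^2,\qquad\sum_{k\le N_0}|\phi(g_k)|\le\tfrac32N_0\|\phi\|_1,\qquad\phi\in\Pi .
\end{equation}

Let $U$ consist of the real functions in the summand with $\mu$ trivial. We claim that for $N\ge C_GM$ we can add points $g_{N_0+1},\dots,g_N$ so that
\begin{equation}\label{fixed}
\sum_{k=1}^N\phi(g_k)=0,\qquad\phi\in U .
\end{equation}
If $U=\{0\}$, as happens for a torus, any points will do. Otherwise, since $T$ contains the centre, $U$ is a space of functions on the quotient $\bar G$ of $G$ by its centre. Let $S$ be the set of representations of $\bar G$ occurring in $\Pi$. In the notation of Lemma~\ref{zero}, $\dim U=u$.

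Scale the Killing norm so that $\bar G$ has diameter $1$. The lengths of the fundamental weights are then bounded by a fixed power of $\dim\bar G$. So for $|X|=1$ and $\phi\in U$, the function $s\mapsto\phi(ge^{sX})$ is a trigonometric sum with frequencies at most $F=2A(\dim\bar G)^c$. By the Riesz interpolation formula, its derivative is its convolution with a measure of total variation $F$. Hence $\|X\phi\|_1\le F\|\phi\|_1$. Lemma~\ref{zero} gives $u\log(F\dim\bar G)\lesssim C_GM$. By \eqref{frame}, Proposition~\ref{crude} applies on $\bar G$ to $\ell(\phi)=-\sum_{k\le N_0}\phi(g_k)$. Lifting its points to $G$ proves \eqref{fixed}.

Choose a homomorphism $\iota:\R/\Z\to T$ along which the characters occurring in $\Pi$, together with the trivial one, remain distinct. For each nontrivial $\mu$ that occurs, write $\mu(\iota(x))=e^{2\pi inx}$, and put
$$
V_n=\big\{x\mapsto(\phi(\iota(x)g_k))_{k=1}^N:\phi\in\Pi^\mu\big\},\qquad m_n=2\dim\Pi^\mu/N_0 .
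$$
By \eqref{nik} and \eqref{frame}, this is a system on $N$ circles, and its total mass is at most $2M/N_0\le\epsilon_0$. Theorem~\ref{circles} gives $x_1,\dots,x_N$ such that $\sum_k\phi(\iota(x_k)g_k)=0$ whenever $\phi\in\Pi^\mu$ with $\mu$ nontrivial. For $\phi\in U$ the same sum vanishes by \eqref{fixed}. Thus the points $\iota(x_k)g_k$ form a design of size $N$. The only dependence on $G$ came from Lemma~\ref{zero}. \qed

\end{document}
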